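\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde{O}}

\begin{document}

\title{Planar Bottleneck Matching for General Norms\\ in Almost Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A bottleneck matching between two sets of $n$ points in the plane is a perfect matching whose longest edge is as short as possible. We compute one exactly in $n^{1+o(1)}$ expected time. The coordinates may be arbitrary real numbers, and lengths may be measured in the Euclidean norm or in any other norm of constant description complexity. The previous bounds for the Euclidean norm were $O(n^{3/2}\log n)$, by Efrat, Itai and Katz [Algorithmica, 2001], and $O(n^{4/3+\eps})$, by Cabello, Cheng, Cheong and Knauer [SoCG, 2024]. The algorithm also handles points with integer masses, so it computes the $\infty$-Wasserstein and Prokhorov distances between discrete planar distributions in almost linear time.

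The exponent $4/3$ is the cost of representing all pairs of points within a given distance by range searching. We avoid this representation. Given any matching, we construct a flow network of near-linear size in which the matching can gain an inverse polylogarithmic fraction of what it lacks to be maximum. The construction has two parts. The edges of the current matching induce linear orders on the points. A pruned hierarchy of conflict lists, adapted from dynamic nearest neighbor searching, then preserves neighborhoods approximately within every prefix of such an order.
\end{abstract}

\section{Introduction}

Matching two point sets is a basic problem of geometric optimization. Let $A$ and $B$ be planar point sets of equal size. Their \emph{bottleneck distance} is the minimum, over all bijections $\pi\colon A\to B$, of $\max_{a\in A}\|a-\pi(a)\|$. It is a standard measure of similarity between point patterns, and it is the discrete form of the $\infty$-Wasserstein distance.

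For $r\ge 0$, let $G_r$ be the bipartite graph that joins $a\in A$ to $b\in B$ whenever $\|a-b\|\le r$. The bottleneck distance is the least $r$ for which $G_r$ has a perfect matching. As $G_r$ may have quadratically many edges, a fast algorithm must treat it implicitly.

Two ways of doing so are known. The first runs a classical matching algorithm and finds edges on demand with a dynamic geometric data structure. It inherits the $\sqrt n$ phases of the graph algorithm, however fast the data structure is. The second writes $G_r$ as a union of complete bipartite graphs and computes a maximum flow. It inherits the cost of offline disk range searching, which is about $n^{4/3}$.

Our main result is an algorithm that pays neither cost. It reduces the problem to polylogarithmically many maximum flow computations in graphs of near-linear size. Its expected running time is $n^{1+o(1)}$, which is optimal up to the factor $n^{o(1)}$.

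\paragraph{A brief context.}
The first approach goes back to Vaidya~\cite{Vaidya}, who minimized the total length of the matching. For that objective, the dynamic lower envelopes of Agarwal, Efrat and Sharir~\cite{AES}, and later of Kaplan, Mulzer, Roditty, Seiferth and Sharir~\cite{KMRSS}, give near-quadratic time. For the bottleneck objective, Efrat, Itai and Katz~\cite{EIK} obtained $O(n^{3/2}\log n)$ time. Lahn and Raghvendra~\cite{LR} computed a $(1+\eps)$-approximation in about $n^{4/3}$ time, for fixed $\eps$.

The second approach builds on the graph compression of Feder and Motwani~\cite{FM}. Cabello, Cheng, Cheong and Knauer~\cite{CCCK} combined it with almost linear time flow algorithms~\cite{CKLPPS,det}. They obtained $O(n^{1+\eps})$ time for the $L_\infty$-norm, where orthogonal range searching suffices, and $O(n^{4/3+\eps})$ time for the Euclidean plane. The latter is the best earlier bound that we know of.

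In the non-bipartite problem, nearby points form cliques, and Bonnet, Cabello and Mulzer~\cite{BCM} use them to sparsify the graph. No such cliques exist in $G_r$.

\section{Our results and techniques}

The table lists our bounds for the Euclidean norm, with masses polynomially bounded in $n$. The new bounds hold for every fixed norm of constant description complexity, such as $L_p$ for a fixed integer $p$. The algorithms are randomized and always return an exact answer. Theorems~\ref{thm:flow} and~\ref{thm:main} give the precise statements.

\begin{center}
\begin{tabular}{|l|c|c|}
\hline
Problem & Old Bound & New Bound\\
\hline\hline
Maximum matching in $G_r$ & $n^{4/3+\eps}$~\cite{CCCK} & $n^{1+o(1)}$\\
\hline
The same, with supplies and demands & $n^{4/3+\eps}$~\cite{CCCK} & $n^{1+o(1)}$\\
\hline
Bottleneck matching & $n^{4/3+\eps}$~\cite{CCCK} & $n^{1+o(1)}$\\
\hline
$\infty$-Wasserstein distance & $n^{4/3+\eps}$ (method of~\cite{CCCK}) & $n^{1+o(1)}$\\
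\hline
\end{tabular}
\end{center}

We improve a matching $M$ in rounds. Each round computes a maximum matching in a subgraph $H\supseteq M$ of $G_r$ that has a compact representation. Sparsifying a residual graph repeatedly is a familiar plan; see, e.g., Karger and Levine~\cite{KL} for undirected flows. The difficulty is to choose $H$ so that it retains many augmenting paths, although these paths may be very long.

Suppose that an augmenting path uses an edge $ab$, and that $H$ contains another edge $a'b$. If $a$ is adjacent to the partner of $a'$ in $M$, then the path can make a detour through that partner and $a'$. Our first step shows that such detours are available whenever we need them. We cover $G_r$ by \emph{blocks}, in each of which one side is linearly ordered. If $a$ comes after $a'$, then either the detour exists, or $a$ is adjacent to all neighbors of $a'$ in the block. One comparison of keys decides which case holds, so both relations can be represented by orthogonal range searching. Each vertex lies in polylogarithmically many blocks.

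Many detours might compete for the same vertex $a'$. Our second step prevents this. In each block, we select edges so that every vertex set keeps an inverse polylogarithmic fraction of its neighbors, within every prefix of the order. Here we adapt the hierarchy of shallow cuttings in Chan's dynamic convex hull structure~\cite{Chan}, with the pruning rule of Kaplan et al.~\cite[Section~7]{KMRSS}. In those papers, the hierarchy guarantees that many planes of a conflict list are deleted before a hidden plane of that list becomes visible. For us, it guarantees many substitutes for each omitted edge.

\paragraph{Paper outline.}
Section~\ref{sec:prelim} fixes notation and tools. Section~\ref{sec:blocks} constructs the blocks, and Section~\ref{sec:sparse} sparsifies them. Section~\ref{sec:flow} combines the two steps to solve the problem for a given $r$, and Section~\ref{sec:search} finds the optimal $r$. Section~\ref{sec:apps} lists applications.

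\section{Preliminaries}\label{sec:prelim}

Fix a norm whose unit ball $K$ is a semialgebraic set of constant description complexity. All constants may depend on $K$. From now on, $A$ and $B$ have $n$ points in total, and they need not have equal size. Points may coincide, and we do not assume general position. Each point $v$ has a positive integer \emph{mass} $\mu(v)$, and $U\ge n$ is the sum of all masses. For ordinary matchings, all masses are $1$.

We put $L=1+\log_2U$, and $\tO(\cdot)$ hides factors $L^{O(1)}$. \emph{With high probability} means with probability at least $1-U^{-c}$, for a constant $c$ as large as we wish.

Let $H$ be a subgraph of $G_r$. We write $N_H(Y)$ for the set of neighbors of a vertex set $Y$. A \emph{flow} in $H$ assigns nonnegative integers to the edges, with total at most $\mu(v)$ at each vertex $v$. Its \emph{value} is the sum of these integers, and its \emph{support} is the set of edges where it is positive. The maximum value is denoted by $\nu(H)$. By the max-flow min-cut theorem, it equals the least mass of a vertex cover of $H$.

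\paragraph{Model of computation.}
We use the algebraic model of~\cite{KMRSS}: a real RAM in which algebraic operations of constant description complexity on a constant number of input points take constant time. Masses and flows are integers with $O(L)$ bits. We do not need the floor function on reals.

\paragraph{Networks.}
A \emph{network for $H$} is a directed acyclic graph of constant depth in which the points of $A$ have no incoming arcs, the points of $B$ have no outgoing arcs, and $a$ reaches $b$ if and only if $ab\in H$. Its \emph{size} is its number of nodes and arcs. For example, a \emph{biclique} $A'\times B'$ needs one inner node and $|A'|+|B'|$ arcs.

Van den Brand et al.~\cite{det} compute an exact maximum flow in a directed graph with $m$ arcs and integer capacities at most $U$ in deterministic time $m^{1+o(1)}\log U$. We use this as follows.

\begin{lemma}\label{lem:solve}
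Given a network of size $m$ for $H$, we can find a maximum flow in $H$, with support of size $O(m)$, and a vertex cover of $H$ of mass $\nu(H)$, in time $m^{1+o(1)}L$.
\end{lemma}
\begin{proof}
Join a source to each $a\in A$ with capacity $\mu(a)$, and each $b\in B$ to a sink with capacity $\mu(b)$. Give all other arcs capacity $U$. Since the depth is constant, an integral maximum flow decomposes into $O(m)$ paths in $O(m)$ time. A minimum cut has capacity less than $U$, so it consists of arcs at the source and the sink. The corresponding points form the vertex cover.
\end{proof}

\paragraph{Dominance.}
Consider the pairs $(a,b)$ with $\alpha(a)\le\beta(b)$, or with $\alpha(a)<\beta(b)$, for real keys $\alpha,\beta$. Sorting the keys and halving recursively partitions these pairs into bicliques, with each element in $O(L)$ of them. By iteration, the pairs that satisfy a constant number of such comparisons have a network of size $\tO(n)$, computable in $\tO(n)$ time.

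\paragraph{Random samples.}
Choose each of $m\le U$ elements independently with probability $\phi$. With high probability, the sample has size $O(\phi m+L)$. Moreover, in any fixed family of $U^{O(1)}$ subsets, every member disjoint from the sample has size $O(L/\phi)$ with high probability. These facts follow from Chernoff's bound and the union bound.

\section{From a matching to ordered blocks}\label{sec:blocks}

Fix $r>0$ and write $G=G_r$. If $K$ is a polygon, then $G$ is defined by a constant number of comparisons $\ell(b)\le\ell(a)+r$, with $\ell$ linear. In that case $G$ itself has a network of size $\tO(n)$. So we assume in this section and the next that $K$ is not a polygon.

Let $M$ be a matching in $G$, and let $M(v)$ denote the partner of a matched vertex $v$. A \emph{block} is a pair $(P,Q)$, with $P\subseteq A$ and $Q\subseteq B$ or vice versa, that has the following two properties.
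\begin{itemize}
\item[(B1)] Each $b\in Q$ has coordinates $(x_b,y_b)$, and each $a\in P$ has a function $F_a$ on an interval containing all $x_b$, such that $ab\in G$ if and only if $y_b\le F_a(x_b)$. Each difference $F_a-F_{a'}$ is monotone, in a known direction.
\item[(B2)] There are keys $p,q\colon P\to\mathbb R$ such that, whenever $p(a)\ge p(a')$:
\begin{itemize}
\item[(i)] if $q(a)\ge q(a')$, then $a$ is adjacent to every neighbor of $a'$ in $Q$;
\item[(ii)] if $q(a)<q(a')$, then $a'$ is unmatched or $a$ is adjacent to $M(a')$.
\end{itemize}
\end{itemize}
The block \emph{covers} the edges of $G$ between $P$ and $Q$. The partners $M(a')$ need not lie in $Q$.

\subsection{Cells and frames}

As $K$ is not a polygon, it has infinitely many exposed points, that is, points that are the only contact of $K$ with some supporting line. Fix four pairwise linearly independent ones, $e_1,\dots,e_4$. For each $i$, choose linear coordinates $(x,y)$ in which $e_i=(1,0)$ and $|x|<1$ on $K\setminus\{\pm e_i\}$. We call these coordinate systems \emph{frames}.

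In a given frame, let $S=\{(x,y):|x|<r,\ y>0\}$, and let $g\colon(-r,r)\to\mathbb R$ be the concave function whose graph is the upper boundary of $rK$. Then
\begin{equation}\label{eq:edge}
\|v\|\le r\iff y_v\le g(x_v),\qquad\text{for } v\in S.
\end{equation}
Since $K=-K$, this remains true if both coordinates are negated.

A boundary point of $rK$ lies in $S$ or $-S$ for frame $i$ unless it is $\pm re_i$. The sets $\pm S$ are open and the boundary is compact. By the Lebesgue number lemma, there is a constant $\eta>0$ with the following property: every set of Euclidean diameter at most $\eta r$ that meets the boundary of $rK$ is contained in $S$ or in $-S$ for at least three of the four frames.

Take any $r_0$ with $r_0\le r\le 2r_0$. Along each original coordinate axis, sort the points and cover them greedily by disjoint slabs of width $\eta r_0/3$. The intersections of slabs that contain points are our \emph{cells}. Each cell has $O(1)$ cells within distance $2r_0$, and we find them by sorting.

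A pair of cells $(\sigma,\tau)$ is \emph{complete} if the difference set $\tau-\sigma$ lies in $rK$, \emph{empty} if it misses $rK$, and \emph{mixed} otherwise. For a mixed pair, the convex set $\tau-\sigma$ has diameter at most $\eta r$ and meets the boundary of $rK$. So it excludes at most one frame. Hence, \emph{for any three mixed pairs, there is a frame in which each of the three difference sets lies in $S$ or in $-S$.}

\subsection{Separated pairs}

We need an auxiliary decomposition. Suppose that each element $v$ of $A'\subseteq A$ and $B'\subseteq B$ carries two real numbers $x_v$ and $u_v$. Let $P\subseteq A'$ and $Q\subseteq B'$, or vice versa, and put $w=\max_{a\in P}x_a-\min_{a\in P}x_a$. We call $(P,Q)$ \emph{separated} if
\[
x_b-u_a\ge 2w\ \text{ for all } a\in P,\ b\in Q,\qquad\text{or}\qquad
x_b-u_a\le -2w\ \text{ for all } a\in P,\ b\in Q.
\]
The following proof uses a semi-separated pair decomposition~\cite{Var}. We construct it with ring separators, following Abam and Har-Peled~\cite{AH}.

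\begin{lemma}\label{lem:sep}
We can cover $A'\times B'$ by separated pairs so that each element lies in $O(L^2)$ of them. The time is $\tO(|A'|+|B'|)$ with high probability.
\end{lemma}
\begin{proof}
Place $a\in A'$ at the location $(x_a,u_a)$, and $b\in B'$ at the location $(u_b,x_b)$. In this proof, distances are $L_\infty$-distances.

Suppose that $P\subseteq A'$ lies in a square of side $s$, and that $Q\subseteq B'$ has distance at least $10s$ from the square. The elements of $Q$ at least $2s$ above the square form a separated pair $(P,\cdot)$, and so do those at least $2s$ below it. The remaining elements have their values $x_b$ in an interval of length $5s$, and they lie at least $10s$ to the left or to the right of the square. They give two separated pairs $(\cdot,P)$. Exchanging the coordinates gives the same conclusion with $A'$ and $B'$ exchanged. The case $s=0$ takes care of coinciding locations.

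It thus suffices to cover all pairs of distinct locations by pairs of sets, one inside a square of some side $s$ and the other at distance at least $10s$ from it. Let there be $m$ locations. For $m\le 50$, use singletons.

Otherwise, let $2\rho^*>0$ be the side of a smallest square with at least $m/50$ locations. Pick a random location $z$, and let $\rho$ be the least radius around $z$ that includes at least $m/50$ locations. With probability at least $1/50$, the location $z$ lies in that smallest square, and then $\rho\le2\rho^*$. In this case, the square of radius $2\rho$ around $z$ is covered by $25$ squares of side less than $2\rho^*$, so it contains at most $m/2$ locations. We repeat the choice until this last condition holds.

Divide $[\rho,2\rho]$ into $m$ equal intervals. One of them contains, in its interior, no distance from $z$ to a location. It splits the locations into an inner set, of size between $m/50$ and $m/2$, and an outer set, at distance at least $\rho/m$ from each other.

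Pair the inner set with all locations farther than $50\rho$ from $z$. For each $\delta=2^i\rho/m\le52\rho$, $i\ge0$, distribute the locations within $50\rho$ of $z$ into a grid of side $\delta/12$, by binary search. Pair any two grid squares whose distance lies in $[10\delta/12,2\delta]$. This covers all pairs of these locations with distance in $[\delta,2\delta)$. So all inner--outer pairs are covered, and each location has been used $O(L)$ times. Finally, recurse on the inner and the outer set. The recursion depth is $O(L)$.
\end{proof}

\subsection{Constructing the blocks}

\begin{lemma}\label{lem:blocks}
The edges of $G$ that do not belong to a complete pair of cells can be covered by blocks, so that each vertex lies in $O(L^2)$ blocks. The time is $\tO(n)$ with high probability.
\end{lemma}
\begin{proof}
Fix a mixed pair $(\sigma,\tau)$. We partition $A\cap\sigma$ into $O(1)$ classes. The \emph{easy} class consists of the unmatched points and of the points whose partner lies in a cell $\sigma'$ with $(\sigma,\sigma')$ complete. The other points are classified by the cell of their partner. We partition $B\cap\tau$ in the same way. It suffices to cover $A'\times B'$, for one class $A'\subseteq A\cap\sigma$ and one class $B'\subseteq B\cap\tau$.

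If $A'$ is not easy, let $\sigma'$ be the cell of its partners. Define $\tau'$ likewise for $B'$. Choose a frame in which $\tau-\sigma$, and those of $\sigma'-\sigma$ and $\tau'-\tau$ that are defined, each lie in $S$ or in $-S$. Negating the coordinates if necessary, assume that $\tau-\sigma\subseteq S$. This situation is preserved if we exchange $A$ with $B$ and negate the coordinates. We use this symmetry below.

For $a\in A'$, put $F_a(x)=y_a+g(x-x_a)$. Since $g$ is concave,
\begin{equation}\label{eq:mono}
x_a\ge x_{a'}\ \Longrightarrow\ F_a-F_{a'}\text{ is nondecreasing.}
\end{equation}
With~\eqref{eq:edge}, this gives (B1) for all $P\subseteq A'$ and $Q\subseteq B'$. It remains to arrange (B2).

\medskip\noindent\textbf{Case 1:} One class is easy. By symmetry, let it be $A'$. Take the block $(A',B')$, with any injective $p$ and with $q=-p$. Then (i) applies only when $a=a'$, and (ii) holds by the definition of the easy class.

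\medskip\noindent\textbf{Case 2:} $\sigma'-\sigma\subseteq S$ or $\tau-\tau'\subseteq S$. By symmetry, assume the former. The functions $F_a$ are then defined on an interval containing the $x$-ranges of both $\tau$ and $\sigma'$, and they describe adjacency to the points of $B$ in both cells.

By dominance, partition $A'\times B'$ into products $P\times Q$, with each vertex in $O(L)$ of them, such that within a product either always $x_{M(a)}\le x_b$ or always $x_{M(a)}>x_b$. For a product of the first kind, put
\[
x_0=\min_{b\in Q}x_b,\qquad p(a)=F_a(x_0),\qquad q(a)=x_a .
\]
Let $p(a)\ge p(a')$. If $q(a)\ge q(a')$, then~\eqref{eq:mono} gives $F_a\ge F_{a'}$ for $x\ge x_0$. All of $Q$ lies there, which proves (i). Otherwise, $F_a\ge F_{a'}$ for $x\le x_0$. The point $M(a')$ lies there and is adjacent to $a'$, which proves (ii). For a product of the second kind, take $x_0=\max_{b\in Q}x_b$ and $q(a)=-x_a$, and exchange left and right.

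\medskip\noindent\textbf{Case 3:} $\sigma-\sigma'\subseteq S$ and $\tau'-\tau\subseteq S$. For $v\in A'\cup B'$, put $u_v=2x_v-x_{M(v)}$, and apply Lemma~\ref{lem:sep}. We claim that every separated pair $(P,Q)$ is a block. By symmetry, assume that $P\subseteq A'$.

Suppose first that $x_b-u_a\ge2w$ throughout. For all $a,a',a''\in P$ and $b\in Q$,
\[
(x_b-x_{a''})-(x_a-x_{M(a')})=(x_b-u_{a'})+(x_{a'}-x_{a''})+(x_{a'}-x_a)\ge0 .
\]
Hence $t=\min_{a\in P,\,b\in Q}(x_b-x_a)$, which lies in $(-r,r)$, satisfies
\begin{equation}\label{eq:t}
x_a-x_{M(a')}\le t\le x_b-x_a\qquad\text{for all } a,a'\in P,\ b\in Q.
\end{equation}
Let $\kappa$ be the right derivative of $g$ at $t$. The function $\hat g(z)=g(z)-\kappa z$ is nondecreasing for $z\le t$ and nonincreasing for $z\ge t$. For every point $v$, put $p(v)=x_v$ and $q(v)=y_v-\kappa x_v$. Fix $a'\in P$ and let $c=M(a')$. By~\eqref{eq:edge}, for $a\in P$ and $b\in Q$,
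\begin{align*}
ab\in G&\iff q(b)-q(a)\le\hat g(x_b-x_a),\\
ac\in G&\iff q(a)-q(c)\le\hat g(x_a-x_c).
\end{align*}
Compare these conditions for $a'$ and for a point $a$ with $p(a)\ge p(a')$. By~\eqref{eq:t}, passing from $a'$ to $a$ moves both arguments of $\hat g$ toward $t$ without crossing it. So neither right-hand side decreases. If $q(a)\ge q(a')$, the first left-hand side does not increase, which proves (i). Otherwise the second left-hand side decreases, which proves (ii), since $a'c\in G$.

If $x_b-u_a\le-2w$ throughout, take $t=\max(x_b-x_a)$ and $p(v)=-x_v$. The inequalities~\eqref{eq:t} are reversed, both arguments again move toward $t$, and the same proof applies.

\medskip
Each vertex takes part in $O(1)$ pairs of classes, so the bounds follow.
\end{proof}

\section{Sparsifying a block}\label{sec:sparse}

Fix a block $(P,Q)$ and any linear order on $P$. In this section we use only (B1). We identify $a\in P$ with the graph of $F_a$ and call it a \emph{curve}. The neighbors of a point $b\in Q$ are then the curves that pass through or above $b$. The sorted values $x_b$, for $b\in Q$, are the \emph{columns}.

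\paragraph{Envelope trees.}
Break ties in height in favor of the earlier curve. By (B1), one curve is higher than another on a prefix or a suffix of the columns. So the upper envelope of $m$ curves partitions the columns into at most $m$ intervals. Two envelopes are merged by overlaying their intervals and performing a binary search in each part.

The \emph{envelope tree} of $C\subseteq P$ is a balanced binary tree over the ordered set $C$ that stores the envelope of each subtree. It is built in $\tO(|C|)$ time. By the usual descents, it finds in $\tO(1)$ time the first neighbor in $C$ of a point, or the highest curve of a prefix of $C$ at a column. It also reports the $j$ curves of a prefix that pass strictly above a given point on a column, in $\tO(1+j)$ time.

\subsection{Conflict lists}

The next lemma plays the role of a shallow cutting. Its proof uses random sampling in the manner of Clarkson and Shor~\cite{CS}. The \emph{first $k$ neighbors} of a point are all of its neighbors if it has fewer than $k$.

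\begin{lemma}\label{lem:lists}
There is $\lambda=\Theta(L^2)$ such that, given $C\subseteq P$ and an integer $k\ge1$, we can compute a family of subsets of $C$, called \emph{lists}, and assign a list $\Gamma(b)$ to each $b\in Q$, with the following properties with high probability.
\begin{enumerate}
\item[(a)] $\Gamma(b)$ contains the first $k$ neighbors of $b$ in $C$.
\item[(b)] Each list has size at most $\lambda k$, and the total size of the lists is at most $\lambda|C|$.
\item[(c)] The time is $\tO(|C|+|Q|)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $R\subseteq C$ be a sample with probability $1/(2k)$. For $a\in R$, let $J_a$ be the set of columns where $a$ is strictly above all earlier curves of $R$. This is an interval, possibly empty.

We find $J_a$ by binary search, using the envelope tree of $R$. At a probed column, we compare $a$ with the highest earlier sampled curve $o$. If the column is not in $J_a$, then the monotonicity of $F_a-F_o$ excludes all columns on a known side of it. Once a column of $J_a$ is found, two more searches give the endpoints.

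We now insert the curves of $R$ in order, and maintain a partition of the columns into intervals called \emph{pieces}. Each piece has an \emph{owner}, which is a highest inserted curve throughout the piece. Initially there is one piece, owned by a dummy curve at $-\infty$. Inserting $a$ destroys the pieces that meet $J_a$. If $J_a\ne\emptyset$, it creates the piece $J_a$, owned by $a$, and at most two remnants, which keep their owners. At most $3|R|+1$ pieces ever exist.

The list of a piece consists of the curves of $C$ that precede the curve destroying the piece, and that are strictly above its owner at one of its two end columns. If the piece is never destroyed, the first condition is dropped. Two queries in the envelope tree of $C$ produce the list.

A list contains no curve of $R$, and it is determined by a prefix, an owner and two columns. So it belongs to a fixed family of $U^{O(1)}$ sets, and has size $O(kL)$ with high probability. There are $O(|C|/k+L)$ lists, each also of size at most $|C|$. Their total size is therefore $O(|C|L)$.

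For $b\in Q$, let $z$ be its first neighbor in $R$. Take the piece that contains $x_b$ just before $z$ is inserted, or at the end if there is no $z$. Its owner passes strictly below $b$. Every neighbor of $b$ is thus strictly above the owner at $x_b$ and, by monotonicity, at an end column of the piece. Hence the list of this piece contains all neighbors of $b$ in $C$ that precede $z$. With probability at least $(1-1/(2k))^k\ge1/2$, these include the first $k$ neighbors.

We take the lists of $\Theta(L)$ independent samples. For each $b$, we use a sample in which $z$ comes latest or does not exist. This gives (a), (b) and (c).
\end{proof}

Within a list, a few subsets suffice to approximate all neighborhoods from the inside.

\begin{lemma}\label{lem:cores}
In Lemma~\ref{lem:lists}, we can also compute $L^{O(1)}$ subsets of each list, called \emph{cores}, and assign to each $b\in Q$ a core of $\Gamma(b)$. This core always consists of neighbors of $b$. With high probability, it omits fewer than $k/4$ of the neighbors of $b$ in $\Gamma(b)$, and the time is $\tO(|C|+|Q|)$.
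\end{lemma}
\begin{proof}
Fix a list $\Gamma$, and sample it with probability $\min\{1,cL/k\}$, for a large constant $c$. With high probability, the sample has size $L^{O(1)}$. Add dummy curves at $\pm\infty$. The sign of the difference of two curves changes at most twice along the columns, counting zero as a sign. By binary searches, we cut the columns into $L^{O(1)}$ intervals on which these signs are constant for all sampled pairs.

For such an interval $I$ and a sampled curve $o$, the core $(I,o)$ consists of the curves of $\Gamma$ that are at least as high as $o$ at both ends of $I$. We compute all cores by brute force.

Let $b$ be a point with $\Gamma(b)=\Gamma$ and $x_b\in I$. At the column $x_b$, let $o$ be a lowest sampled curve through or above $b$, and let $o'$ be a highest sampled curve strictly below $b$. We assign the core $(I,o)$ to $b$. By monotonicity, its curves are at least as high as $o$ at $x_b$, so they are neighbors of $b$.

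An omitted neighbor is strictly below $o$ at some end of $I$. It is also strictly above $o'$ at $x_b$, and hence at some end of $I$. No sampled curve has both properties: the signs are constant on $I$, so it would lie strictly between $o'$ and $o$ at $x_b$. The set of curves of $\Gamma$ with both properties is determined by two curves and two columns. It thus belongs to a fixed family of $U^{O(1)}$ sets, and has size less than $k/4$ with high probability.
\end{proof}

\subsection{A pruned hierarchy}

Let $C\subseteq P$ be nonempty. Put $h=\lceil\log_2|C|\rceil$, $\theta=2(h+1)\lambda$ and $C_h=C$. For the levels $j=h,h-1,\dots,0$, we do the following.
\begin{enumerate}
\item Apply Lemmas~\ref{lem:lists} and~\ref{lem:cores} to $C_j$, with $k=2^j$. Let $\Gamma_j(b)$ be the list of $b$. \emph{Select} all edges between each $b\in Q$ and its core.
\item \emph{Prune} every curve of $C_j$ that belongs to more than $\theta$ lists of the levels $h,\dots,j$ together. Let $C_{j-1}$ be the set of remaining curves.
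\item For each list $\Gamma$ of level $j$, call $\Gamma\cap C_{j-1}$ a \emph{trimmed list}.
\end{enumerate}
The lists of all levels have total size at most $(h+1)\lambda|C|$, so at most half of $C$ is pruned. Every curve belongs to at most $\theta$ trimmed lists. The selected edges form one biclique per core, and these bicliques have total size $\tO(|C|+|Q|)$.

The next lemma corresponds to the lookahead argument of~\cite{Chan,KMRSS}. We assume that all applications of Lemmas~\ref{lem:lists} and~\ref{lem:cores} succeed.

\begin{lemma}\label{lem:look}
Let $E$ be the set of selected edges. For every $Y\subseteq Q$ and every prefix $T$ of $P$,
\[
|N_G(Y)\cap T\cap C_{-1}|\le4\lambda\theta\,|N_E(Y)\cap T|.
\]
\end{lemma}
\begin{proof}
Put $X=N_E(Y)\cap T$. Call a trimmed list \emph{heavy} if at least a fraction $1/(4\lambda)$ of it lies in $X$. Every curve is in at most $\theta$ trimmed lists, so the heavy lists have total size at most $4\lambda\theta|X|$. It suffices to show that every $a\in T\cap C_{-1}$ with a neighbor $b\in Y$ lies in a heavy list.

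Let $j\ge0$ be the least level such that $a$ is among the first $2^j$ neighbors of $b$ in $C_j$. Level $h$ has this property, so $j$ exists. The trimmed list $\Gamma=\Gamma_j(b)\cap C_{j-1}$ contains $a$.

We claim that $\Gamma$ contains at least $2^j/2$ neighbors of $b$ from $T$. For $j=0$, the curve $a$ is one. For $j\ge1$, by the minimality of $j$, the point $b$ has $2^{j-1}$ first neighbors in $C_{j-1}$ that all precede $a$. Since they precede $a$, they lie in $T$, and they are among the first $2^j$ neighbors of $b$ in $C_j$. So they lie in $\Gamma$.

The core of $b$ at level $j$ omits fewer than $2^j/4$ of these neighbors, and the others belong to $X$. Hence $|\Gamma\cap X|\ge2^j/4\ge|\Gamma|/(4\lambda)$.
\end{proof}

We repeat the construction on the pruned curves until none remain. This takes $O(L)$ repetitions. To account for masses, we first partition $P$ into $O(L)$ classes, within which masses differ by a factor of at most $2$, and we treat each class separately. Summing Lemma~\ref{lem:look} over the repetitions and the classes, and using $\lambda\theta=O(L^5)$, we obtain the main result of this section.

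\begin{theorem}\label{thm:prefix}
Given a block $(P,Q)$ and a linear order on $P$, we can compute a union $E$ of bicliques of $G$ between $P$ and $Q$ with the following properties with high probability. The time and the total size of the bicliques are $\tO(|P|+|Q|)$, and
\[
\mu\bigl(N_G(Y)\cap T\bigr)\le O(L^6)\,\mu\bigl(N_E(Y)\cap T\bigr)
\]
holds simultaneously for all $Y\subseteq Q$ and all prefixes $T$ of $P$.
\end{theorem}

\section{Maximum flows for a given distance}\label{sec:flow}

\subsection{The subgraph of one round}

Let $M$ be a matching in $G$ in which partners have equal mass. We regard $M$ as the flow that saturates its matched vertices, and we write $|M|$ for its value.

We compute the blocks of Lemma~\ref{lem:blocks}. In each block $(P,Q)$, we order $P$ by nondecreasing $p$ and compute the set $E$ of Theorem~\ref{thm:prefix}. The graph $H$ consists of $M$, the edges of all complete pairs of cells, and, for each block, the edge sets
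\begin{align*}
H_1&=\{ab:\ a\in P,\text{ and some } a'b\in E \text{ has } p(a)\ge p(a'),\ q(a)\ge q(a')\},\\
H_2&=\{aM(a'):\ a,a'\in P,\ a'\text{ is matched},\ p(a)\ge p(a'),\ q(a)<q(a')\}.
\end{align*}
Note that $E\subseteq H_1$. By (B2), we have $H\subseteq G$, whatever the random choices.

The set $H_2$ is a dominance relation. For $H_1$, we take a dominance network from $P$ to a new copy of $P$, followed by the bicliques of $E$ from this copy to $Q$. If $P\subseteq B$, we reverse all arcs. So, with high probability, we obtain a network for $H$ of size $\tO(n)$ in $\tO(n)$ time.

\begin{lemma}\label{lem:cover}
With high probability, every vertex cover $Z$ of $H$ extends to a vertex cover of $G$ by adding vertices of total mass $O(L^8)\,(\mu(Z)-|M|)$.
\end{lemma}
\begin{proof}
Let $Z'$ consist of the vertices of $Z$ that are unmatched or whose partner is also in $Z$. As $Z$ covers $M$ and partners have equal mass,
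\[
\mu(Z')\le2\,(\mu(Z)-|M|).
\]

Consider a block $(P,Q)$ with $P\not\subseteq Z$. Let $a$ be the last element of $P\setminus Z$, let $T$ be the prefix of $P$ that ends with $a$, and let $Y=Q\setminus Z$. We claim that
\[
N_E(Y)\cap T\subseteq Z'.
\]
Let $a'b\in E$, with $a'\in T$ and $b\in Y$. Then $p(a)\ge p(a')$, and $a'\in Z$ because $a'b\in H$. If $q(a)\ge q(a')$, then $ab$ is an edge of $H_1$ with no endpoint in $Z$, which is impossible. So $q(a)<q(a')$. If $a'$ is matched, then $aM(a')\in H_2$, and this forces $M(a')\in Z$. Whether matched or not, $a'$ lies in $Z'$.

We add $N_G(Y)\cap T$ to the cover. Every uncovered edge of the block joins $T$ to $Y$, so all its edges are now covered. By Theorem~\ref{thm:prefix} and the claim, the added mass is $O(L^6)\,\mu(Z'\cap P)$. Each vertex lies in $O(L^2)$ blocks, and every edge of $G$ outside the blocks belongs to $H$. Summing over the blocks proves the lemma.
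\end{proof}

\subsection{The algorithm}

We maintain a flow $f$ in $G$, initially zero, whose support has size $O(nL)$. A round has four steps.
\begin{enumerate}
\item \emph{Split the points.} For each edge $e$ of the support, give each endpoint a copy of mass $f(e)$, and match these two copies in $M$. The unused mass of a point, if any, becomes an unmatched copy. There are $O(nL)$ copies, $U$ and $\nu(G)$ are unchanged, and $|M|$ is the value of $f$.

\item \emph{Solve the subgraph.} Build the network for $H$ on the copies. If the construction exceeds its bounds on time or size, abandon the round. Otherwise, use Lemma~\ref{lem:solve} to find a maximum flow in $H$ and a vertex cover $Z$ of mass $\nu(H)$. Merging the copies turns this flow into the new $f$.

\item \emph{Reduce the support.} For $i=0,1,\dots,\lfloor\log_2U\rfloor$, all current edge values are multiples of $2^i$. Partition the edges that carry odd multiples into cycles and a forest, in linear time. The cycles are even; add and subtract $2^i$ alternately along each of them. Set aside $2^i$ units from each forest edge. At the end nothing remains, and the units set aside form a flow with the same vertex totals and with support of size $O(nL)$.

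\item \emph{Test for optimality.} For each block, query the envelope tree of $P\setminus Z$ with each point of $Q\setminus Z$. If no edge is found, stop.
\end{enumerate}

When the algorithm stops, $Z$ is a vertex cover of $G$ on the copies, and its mass equals the value of $f$. So the output is always a maximum flow.

Since $M\subseteq H$, the value of $f$ never decreases. Call a round \emph{successful} if it is not abandoned and the conclusion of Lemma~\ref{lem:cover} holds. Each round is successful with high probability. In that case, for some $\gamma=O(L^8)$,
\[
\nu(G)-|M|\le\gamma\,\bigl(\nu(H)-|M|\bigr).
\]
Thus a successful round multiplies the difference between $\nu(G)$ and the value of $f$ by at most $1-1/\gamma$. This difference is an integer and at most $U$, so it vanishes after $O(\gamma L)$ successful rounds. In the next successful round $\mu(Z)=|M|$. Then Lemma~\ref{lem:cover} adds no vertex, so $Z$ covers $G$ and the algorithm stops.

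Together with the polygonal case, which needs just one application of Lemma~\ref{lem:solve}, this proves the following theorem.

\begin{theorem}\label{thm:flow}
Fix a planar norm of constant description complexity. Given point sets $A$ and $B$ of total size $n$, with positive integer masses of sum $U$, and given $r>0$, we can compute a maximum flow in $G_r$ in $n^{1+o(1)}\log^{O(1)}U$ expected time. For unit masses, this is a maximum matching, and the expected time is $n^{1+o(1)}$.
\end{theorem}

\section{Finding the bottleneck distance}\label{sec:search}

Given an integer $D$ with $1\le D\le\min\{\mu(A),\mu(B)\}$, we want the least $r^*$ with $\nu(G_{r^*})\ge D$. It is the distance between some point of $A$ and some point of $B$. Sorting detects and solves the case $r^*=0$, so assume that $r^*>0$. Theorem~\ref{thm:flow} decides whether a given $r$ satisfies $r\ge r^*$. We now apply Megiddo's parametric search~\cite{Meg}. Only the geometric part of our algorithm has to be parallel, because the flow computations never inspect $r$.

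\paragraph{Fixing the cells.}
A well-separated pair decomposition~\cite{CK} gives, in $O(n\log n)$ time, a set $W$ of $O(n)$ numbers such that every positive distance between input points lies in $[w,2w]$ for some $w\in W$. By binary search, we find the least $r_1\ge r^*$ in $W\cup2W$. Then $r_0=r_1/2\le r^*$. One more decision detects whether $r^*=r_0$. Otherwise $r^*\in(r_0,2r_0]$, and we can use the same cells for all $r$ in this interval.

\paragraph{The tests that depend on $r$.}
With the cells fixed, the algorithm depends on $r$ only through the following tests:
\begin{itemize}
\item locating a set $\tau-\sigma$ relative to $rK$ and to $\pm S$;
\item comparing two keys;
\item comparing the height of a curve, at a column, with another curve or with a point.
\end{itemize}
Each is a semialgebraic condition of constant complexity on $r$ and on $O(1)$ input coordinates. This includes the keys that involve the derivative $\kappa$. So the outcome of a test changes at only $O(1)$ \emph{critical values} of $r$, which we can compute in constant time.

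The tests of a round can be arranged in $L^{O(1)}$ batches, such that all tests of a batch are known when the batch begins. Classifying the cell pairs and choosing the frames takes one batch. Keys are sorted by a sorting network of depth $O(L^2)$~\cite{Bat}. All blocks are processed side by side, and each applies Lemmas~\ref{lem:lists} and~\ref{lem:cores} only $L^{O(1)}$ times.

Within such an application, an envelope tree is built one height at a time, by independent binary searches. The searches for the intervals $J_a$ are independent of one another. So are the tree queries, which descend one height at a time, and the searches and comparisons that define and assign the cores. Step~4 of a round is handled in the same way. Once these outcomes are known, the pieces and the pruning need no further tests. Neither Lemma~\ref{lem:sep} nor the flow computations need any. If $K$ is a polygon, only the sorting is needed.

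\paragraph{The simulation.}
We run the algorithm with an unspecified $r$, and maintain an interval $(r^-,r^+]$ that contains $r^*$. For each batch, a binary search with $O(L)$ decisions shrinks the interval until its interior contains no critical value of the batch. All tests of the batch then have fixed outcomes on $(r^-,r^+)$, and we continue with these outcomes.

For a given input, only finitely many tests are possible. So there is a fixed value slightly below $r^*$ such that, for all random choices, the simulation coincides with the run at that value. Its expected number of rounds is therefore $L^{O(1)}$.

When the simulation stops, it is a valid run for every $r\in(r^-,r^+)$. The output of a run is always correct, so $\nu(G_r)$ is constant on this interval. It is less than $D$ for $r<r^*$. Hence $r^*$ is not in the interior of the interval, and $r^*=r^+$. A last application of Theorem~\ref{thm:flow} gives the flow. We have made $L^{O(1)}$ decisions in expectation, which proves our main result.

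\begin{theorem}\label{thm:main}
Fix a planar norm of constant description complexity. Let $A$ and $B$ be point sets of total size $n$, with arbitrary real coordinates and with positive integer masses of sum $U$. Let $1\le D\le\min\{\mu(A),\mu(B)\}$ be an integer. We can compute the least $r$ for which $G_r$ has a flow of value $D$, and such a flow, in $n^{1+o(1)}\log^{O(1)}U$ expected time.
\end{theorem}

\paragraph{Remark.}
The factor $n^{o(1)}$ comes only from Lemma~\ref{lem:solve}. Apart from $L^{O(1)}$ maximum flow computations on graphs of size $\tO(n)$, the expected time is $\tO(n)$.

\section{Applications}\label{sec:apps}

All statements in this section hold for any fixed planar norm of constant description complexity.

\paragraph{Bottleneck matching.}
With unit masses, Theorem~\ref{thm:main} solves the problem of the introduction. It also solves the partial version, in which a given number of outliers may stay unmatched.

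\begin{corollary}
Given two sets of at most $n$ points in the plane, each of size at least $D$, we can find a matching with $D$ edges between them that minimizes the longest edge, in $n^{1+o(1)}$ expected time. In particular, this bound holds for Euclidean bottleneck matching.
\end{corollary}

\paragraph{Capacitated assignment.}
Give each client mass $1$, give each facility its capacity as mass, truncated to the number of clients, and let $D$ be the number of clients.

\begin{corollary}
Given $n$ clients and at most $n$ facilities in the plane, with positive integer capacities of sum at least $n$, we can assign the clients to the facilities within their capacities, minimizing the largest distance, in $n^{1+o(1)}$ expected time.
\end{corollary}

\paragraph{Distances between distributions.}
Consider two probability distributions whose probabilities are multiples of $1/V$. Scale the probabilities to integer masses. Let $r(D)$ be the value computed by Theorem~\ref{thm:main}, with $r(0)=0$. The $\infty$-Wasserstein distance is $r(V)$.

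By Strassen's theorem~\cite{Str}, the Prokhorov distance is the least $r$ such that some coupling moves at most a fraction $r$ of the mass farther than $r$. It therefore equals
\[
\min_{0\le D\le V}\max\{r(D),\,1-D/V\}.
\]
The first term is nondecreasing in $D$ and the second is decreasing, so a binary search finds the minimum.

\begin{corollary}
Given two probability distributions on $n$ points in the plane, with probabilities that are multiples of $1/V$, we can compute their $\infty$-Wasserstein distance and their Prokhorov distance exactly, in $n^{1+o(1)}\log^{O(1)}(nV)$ expected time.
\end{corollary}

\end{document}
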